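\documentclass[11pt,leqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\vE}{\mathbf E}
\newcommand{\vP}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bz}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\newcommand{\nv}{\|v\|_1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sgn}{sgn}

\title{Superdiffusive exponents and the optimal tail condition\\ for the $(1+1)$-dimensional directed polymer\\ with heavy-tailed disorder}
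\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dey and Zygouras studied the directed polymer with tail exponent $\alpha$ at inverse temperature $n^{-\gamma}$. They found its limits in the diffusive phase and conjectured its exponents in the superdiffusive phase. Berger and Torri proved the conjecture for $\alpha<2$. We prove it for $2<\alpha\le7/2$ and $\gamma_0(\alpha)<\gamma<3/(2\alpha)$, where $\gamma_0(\alpha)\le 3/17$ is explicit. For power tails with $\alpha<7/2$ our bounds match up to constants. As a consequence, Poisson last passage percolation with quadratic cost has the Flory fluctuation exponent $3/(2\alpha-1)$ for $2<\alpha<7/2$. We also give the optimal form of the six-moment theorem: the partition function, with its natural normalization, converges to the solution of the stochastic heat equation if and only if $\pr(\omega>x)=o(x^{-6}(\log x)^{11/2})$.
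\end{abstract}

\section{Introduction}

\subsection{The model}

Let $(\omega_z)_{z\in\Z^2}$ be i.i.d.\ copies of a random variable $\omega$. We write $\pr,\E$ for their law and expectation, and $\bar F(x)=\pr(\omega>x)$. Let $S$ be the simple random walk started at $0$, with law $\vP$ and expectation $\vE$. The partition function and the polymer measure are
\[
Z_{n,\beta}=\vE\Big[e^{\beta\sum_{t=1}^n\omega_{t,S_t}}\Big],\qquad
\frac{d\vP_{n,\beta}}{d\vP}=\frac{e^{\beta\sum_{t=1}^n\omega_{t,S_t}}}{Z_{n,\beta}} .
\]
We let $\beta=\beta_n$ tend to zero with $n$. The exponents $\chi$ and $\xi$ give the orders $n^\chi$ of $|\log Z_{n,\beta_n}-\E\log Z_{n,\beta_n}|$ and $n^\xi$ of $\E\vE_{n,\beta_n}|S_n|$.

Alberts, Khanin and Quastel \cite{AKQ14} proved that if $\omega$ has exponential moments and $\beta_nn^{1/4}\to\hat\beta$, then the normalized partition function converges to $\cZ_{\sqrt2\hat\beta}=u(1,0)$. Here $u$ solves $\partial_tu=\frac12\partial_x^2u+\sqrt2\hat\beta\, u\dot W$ with $u(0,\cdot)=1$. Dey and Zygouras \cite{DZ16} showed that six moments suffice. For $\bar F(x)\approx x^{-\alpha}$ with $2<\alpha<6$ and $\beta_n\approx n^{-\gamma}$, they proved Gaussian fluctuations when $\gamma\ge3/(2\alpha)$. For smaller $\gamma$, in a region that they call $R_5$, they conjectured that
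\begin{equation}\label{flory}
\chi=\frac{3-2\alpha\gamma}{2\alpha-1},\qquad \xi=\frac{1+\alpha(1-\gamma)}{2\alpha-1}.
\end{equation}
At $\gamma=0$ these are the Flory exponents predicted for $2<\alpha<5$ in \cite{Z90,BBP07}.

For $\alpha<2$ the picture is complete, by work of Hambly and Martin \cite{HM07}, Auffinger and Louidor \cite{AL11}, and Berger and Torri \cite{BT19a}. There the largest weights determine $\log Z_{n,\beta_n}$ to leading order. At $\alpha=2$, Ganguly, Ginsburg and Nam \cite{GGN24} and Baslingker, Spivak and Vir\'ag \cite{BSV26} found the growth rate of the last passage time, and \cite{GGN24} also proves concentration. For $\alpha>2$ the small weights dominate the mean, and \eqref{flory} concerns a correction of lower order. This case is posed as an open problem in \cite{BT19a} and is described as open for every last passage model in \cite{GGN24}. We know of no earlier proof of \eqref{flory} at a superdiffusive point with $\alpha>2$.

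We use the following assumptions.
\begin{enumerate}[\bfseries(A)]
\item $\E\omega=0$ and $\E\omega^2=1$.
\item $\bar F(x)=x^{-\alpha}L(x)$ with $L$ slowly varying.
\item $x^\alpha\bar F(x)$ is bounded away from $0$ and $\infty$ for large $x$.
\end{enumerate}
Put
\[
\gamma_0(\alpha)=\max\Big\{\frac{3(\alpha-2)}{\alpha(4\alpha-5)},\ \frac{\alpha-2}{3\alpha-2}\Big\}.
\]
For $2<\alpha\le7/2$ we have $\gamma_0(\alpha)\le3/17$ and $3/(2\alpha)\ge3/7$, so the next theorem always covers $\gamma=1/4$. Also $\gamma_0(\alpha)\to0$ as $\alpha\downarrow2$.

\begin{thm}[$2<\alpha\le7/2$, $\gamma<3/2\alpha$]\label{thm:main}
Assume {\bf(A)}. Let $\beta_n=\hat\beta n^{-\gamma}$ with $\hat\beta>0$, and let $\chi,\xi$ be given by \eqref{flory}.
\begin{enumerate}[\upshape(i)]
\item Assume {\bf(C)} with $2<\alpha<7/2$, and let $\gamma_0(\alpha)\le\gamma<3/(2\alpha)$. There are $c,C\in(0,\infty)$ such that, for all large $n$,
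\[
cn^\chi\le\E\big|\log Z_{n,\beta_n}-\E\log Z_{n,\beta_n}\big|\le Cn^\chi,\qquad
cn^\xi\le\E\vE_{n,\beta_n}|S_n|\le Cn^\xi .
\]
The sequence $n^{-\chi}(\log Z_{n,\beta_n}-\E\log Z_{n,\beta_n})$ is tight, and each of its limit laws has unbounded support.
\item Assume {\bf(B)} with $2<\alpha\le7/2$, and let $\gamma_0(\alpha)<\gamma<3/(2\alpha)$. Then the two expectations in {\upshape(i)} equal $n^{\chi+o(1)}$ and $n^{\xi+o(1)}$.
\end{enumerate}
\end{thm}

Our second result has no small parameter. Take a Poisson process of points $(t,x,w)\in(0,\infty)\times\mathbb R\times(0,\infty)$ with intensity $\frac\alpha2w^{-1-\alpha}\,dt\,dx\,dw$, and set
\[
\mathcal L^\eps_t=\sup\sum_{i=1}^m\Big(w_i-\frac{(x_i-x_{i-1})^2}{2(t_i-t_{i-1})}\Big),\qquad t_0=x_0=0 .
\]
The supremum is over $m\ge0$ and over points with $0<t_1<\dots<t_m\le t$ and $w_i>\eps$. Thus $\mathcal L^1_t$ is a last passage time with Pareto weights. The variable $\mathcal L_1^0$ is the variational problem of \cite{DZ16,BT19a}, which is infinite for $\alpha>2$.

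\begin{thm}[$2<\alpha<7/2$]\label{thm:poisson}
There are $c,C\in(0,\infty)$ such that, for all $t\ge1$,
\[
c\,t^{3/(2\alpha-1)}\le\E|\mathcal L^1_t-\E\mathcal L^1_t|\le C\,t^{3/(2\alpha-1)} .
\]
Moreover $\mathcal L_1^\eps-\E\mathcal L_1^\eps$ is tight as $\eps\downarrow0$, and all its limit laws are non-degenerate.
\end{thm}

Finally, we find the exact range of validity of the two limit theorems that \cite{DZ16} proves for $\alpha>2$. Let $\Lambda_n=\log\E e^{(\beta_n\omega)\wedge1}$.

\begin{thm}[the boundary of the diffusive phase]\label{thm:iff}
Assume {\bf(A)}, and let $\beta_n>0$.
\begin{enumerate}[\upshape(i)]
\item Let $\beta_nn^{1/4}\to\hat\beta\in(0,\infty)$. Then $\log Z_{n,\beta_n}-n\Lambda_n$ converges in law to $\log\cZ_{\sqrt2\hat\beta}$ if and only if
\begin{equation}\label{iff1}
\bar F(x)=o\big(x^{-6}(\log x)^{11/2}\big),\qquad x\to\infty .
\end{equation}
\item Assume {\bf(B)} with $\alpha>2$, and let $\beta_nn^{1/4}\to0$. Then $(\log Z_{n,\beta_n}-n\Lambda_n)/(\beta_nn^{1/4})$ converges in law to $\mathcal N(0,2\pi^{-1/2})$ if and only if
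\begin{equation}\label{iff2}
n^{3/2}\sqrt{\log n}\;\bar F(\beta_n^{-1}\log n)\to0 .
\end{equation}
\end{enumerate}
In both cases, if the condition fails then $\log Z_{n,\beta_n}-n\Lambda_n$ is not tight.
\end{thm}

\begin{rem}
{\upshape Part (i) needs no regular variation. If $\E\omega_+^5<\infty$, then $n\Lambda_n$ differs from the centering of \cite[Theorem 1.1]{DZ16} by $O(n\beta_n^5)=o(1)$. In the arXiv version, that theorem is stated at $\alpha=6$ for every $L$, while its proof uses that $L$ is bounded. Part (i) shows that a restriction is needed, and that the right one is $L(x)=o((\log x)^{11/2})$. For $\alpha<2$, the scale in \eqref{iff2} already appears in \cite{BT19a}.}
\end{rem}

\subsection{Heuristics}

Sites with $\beta\omega\approx k\ge1$ have density $(\beta/k)^\alpha$. In time $t$, an entropy cost of $k$ lets the path move a distance $\sqrt{kt}$. So the polymer visits one such site in each period of length $\tau_k$, where $\tau_k\sqrt{k\tau_k}\,(\beta/k)^\alpha=1$. This gives $\tau_k=\beta^{-2\alpha/3}k^{(2\alpha-1)/3}$. The largest relevant size $K$ solves $\tau_K=n$, and $K\approx n^\chi$.

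The weights of size $k$ contribute about $kn/\tau_k\propto k^{(4-2\alpha)/3}$ to the mean. For $\alpha>2$ this is largest at small $k$. Their contribution to the Efron--Stein bound on the variance is $k^2n/\tau_k\propto k^{(7-2\alpha)/3}$. For $\alpha<7/2$ this is largest at $k=K$, where it equals $K^2$. We can therefore hope to find the order of the fluctuations without computing the mean.

For Theorem \ref{thm:iff}, note that a single site $(t,x)$ matters when $e^{\beta\omega}\vP(S_t=x)\ge1$. This requires $\beta\omega$ to be at least of order $\log n$. A weight of that size is felt throughout a box of area $n\sqrt{n\log n}$.

\subsection{Strategy}

To count the visited weights of size $k$, we need to know that the polymer is stiff on the time scale $\tau_k$. Stiffness follows from concentration, but concentration depends on the count. We break this circle by induction on $k$. The quantity carried through the induction is the moment of order $\delta/k$ of the partition function truncated at $k$, for \emph{every} time-dependent drift of the walk. A bound for all drifts controls the cost of visiting any prescribed chain of sites. This bounds the gain from the next scale, which in turn gives concentration at that scale. The constants do not deteriorate when $\delta$ is small.

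For the lower bounds, we show that forcing the polymer through a typical site at distance $n^\xi$ costs $O(K)$. One weight of size $CK$ at such a site then moves both the path and the free energy.

Several ingredients come from earlier work. First moment sums over chains of large weights are the basis of entropy-controlled last passage percolation \cite{BT19b}, and our form of them is close to the insertion lemma of \cite{BSV26}. Exact shear invariance is a standard tool in continuum models \cite{BCK14}. Our substitute on the lattice rests on a Jensen argument of the kind used by Junk \cite{J20} to compare walks. Concentration comes from the entropy method \cite{BLM13}, which was combined with counts along geodesics in \cite{DHS14}. The recursion in Section \ref{sec:main} follows Alexander's idea \cite{A97} of bounding non-random fluctuations by random ones. The proof of Theorem \ref{thm:iff} refines the truncation scheme of \cite{DZ16}.

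\subsection{What remains open in region $R_5$}

The full conjecture asks for \eqref{flory} in all of $R_5$, together with a limit law. We fall short of it in three ways.

First, for $\alpha>7/2$ the Efron--Stein bound is dominated by the small weights, and one would have to improve it by a power. Such a gain was obtained only recently for rotationally invariant first passage percolation \cite{BSS26}. Second, the condition on $\gamma$ comes from the lattice, where we control the effect of a drift only to first order. Removing it appears to require curvature of the limit shape. Theorem \ref{thm:poisson} has no such restriction. Third, we do not prove that the subsequential limit laws coincide.

\subsection{Roadmap}

Section \ref{sec:drift} fixes the notation and compares different drifts. Section \ref{sec:conc} contains the induction and the upper bounds. Sections \ref{sec:main}, \ref{sec:poisson} and \ref{sec:iff} prove the three theorems. Elementary random walk estimates are in Appendix \ref{sec:aux}.

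\section{Comparing the partition functions with and without drift}\label{sec:drift}

Fix $a\in(2,7/2)$ and $C_0\ge1$. We work with i.i.d.\ weights $(\eta_z)$ that satisfy, for some $\beta>0$,
\begin{equation}\label{hyp}
\E\eta^2\le C_0\beta^2,\qquad \pr(\eta>k)\le\rho_k:=C_0\beta^ak^{-a}\quad\text{for all }k\ge1 .
\end{equation}
Until the end of Proposition \ref{prop:lower}, the constants $c,C$ depend only on $a$ and $C_0$, and $\beta$ is smaller than such a constant. Define
\[
\kappa=\frac3{2a-1}\in\Big(\frac12,1\Big),\quad \tau=\beta^{-2a/3},\quad K_t=(t/\tau)^\kappa,\quad h_t=\sqrt{tK_t},\quad\theta_t=\frac{h_t}t=\frac{K_t}{h_t}.
\]
We call an integer $n$ \emph{admissible} if
\begin{equation}\label{adm}
n\ge\tau\quad\text{and}\quad\tau^{-1}+\beta^2\le C_0\theta_n .
\end{equation}
Since $\theta_t$ is decreasing, all integers $t\in[\tau,n]$ are then admissible too. They satisfy $\theta_t\le\tau^{-1/2}\le1/100$.

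Fix an admissible $n$ and write $K,h,\theta$ for $K_n,h_n,\theta_n$. A \emph{level} is a power of two in $[1,K]$, and $k_*$ is the largest level. Put $D_k=K(K/k)^{1/\kappa-1}$. Then
\begin{equation}\label{scales}
D_1=n/\tau,\qquad nh\rho_k=C_0(K/k)^a,\qquad n(k\rho_k^2)^{1/3}=C_0^{2/3}D_k/k .
\end{equation}
Because $1<1/\kappa<2$, we have, with $j$ running over levels,
\begin{equation}\label{geom}
D_k\ge K,\qquad\sum_{j\ge k}D_j\le CD_k,\qquad\sum_{j\le k}jD_j\le CkD_k .
\end{equation}

For a level $k$, or for $k=\infty$, set
\[
X^k_z=\eta_z\wedge k-\E[\eta\wedge1],\qquad H_k=\sum_{t=1}^nX^k_{t,S_t},\qquad N_k=\#\{1\le t\le n:\eta_{t,S_t}>k\}.
\]
Then $\E X^k\ge0$ and $0\le H_{2k}-H_k\le kN_k$. We write $Y=X^1$ and $\Lambda=\log\E e^Y$. As $Y\le2$, $\E Y=0$ and $\E Y^2\le C_0\beta^2$, we have $0\le2\Lambda\le\log\E e^{2Y}\le C\beta^2$.

Let $\nu$ be a probability on $\Z$ and let $v\in(-1,1)^n$. Under $\vP^{\nu,v}$ the walk has initial law $\nu$ and independent $\pm1$ steps with means $v_1,\dots,v_n$. Unless we say otherwise, $\nu$ is a fixed law on $[-8h,8h]$, and all bounds are uniform in it. Define
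\[
Z_k(v)=\vE^{\nu,v}[e^{H_k}],\qquad T_k(v)=\log Z_k(v),\qquad m_k=\E T_k(0),
\]
and let $\mu_k$ be the corresponding polymer measure. We write $f_k(t,\mu)$ for the expected log-partition function with weights $X^k$, length $t$, initial law $\mu$ and no drift. Thus $m_k=f_k(n,\nu)$.

A \emph{chain} $\bz$ is a sequence of $m\ge0$ sites $z_i=(t_i,x_i)$ with $0=t_0<t_1<\dots<t_m\le n$. We put $\Delta_i=t_i-t_{i-1}$, and we call $\bz$ \emph{$k$-heavy} if all $\eta_{z_i}>k$. Expanding a product gives, for $u\ge0$,
\begin{equation}\label{expand}
e^{uN_k}\le\sum_{\bz}e^{um}\,\ind\{\bz\text{ is $k$-heavy}\}\,\ind\{S\text{ visits }\bz\}.
\end{equation}

We use Jensen's inequality in two ways.
\begin{itemize}
\item[(J1)] If the law of the walk is a mixture, the log-partition function is at least the average of those of the components.
\item[(J2)] Setting the weights at some fixed times to zero cannot increase the expected log-partition function, since it is convex and increasing in the weights and $\E X^k\ge0$. If the steps at these times are deterministic, the times can then be deleted. Indeed, translating the later rows preserves the law of the environment.
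\end{itemize}

\begin{lem}\label{lem:crude}
Let $k$ be a level, $0\le d\le3n$, and $\mu$ a law on $[-2n,2n]$. Then $0\le f_k(d,\mu)\le C(K+\theta d)$.
\end{lem}

\begin{proof}
The lower bound is (J2). In this proof, $H_k$, $N_j$ and chains refer to length $d$, and $\vE$ to the initial law $\mu$. Choose $p_j=cj^{2-a}$ with $\sum_jp_j\le1/2$, and put $u_j=j/p_j\ge1$. Since $H_k\le H_1+\sum_{j<k}jN_j$, H\"older's inequality gives
\[
\log\vE e^{H_k}\le\tfrac12\log\vE e^{2H_1}+\sum_{j<k}p_j\log\vE e^{u_jN_j}.
\]
The first term has mean at most $C\beta^2d$. The walk visits a nonempty chain with probability at most $\ind\{|x_1|\le5n\}\prod_{i\ge2}e^{-(x_i-x_{i-1})^2/2\Delta_i}$. We apply \eqref{expand} and the subadditivity of $x\mapsto x^{1/u_j}$, sum over the positions, and use Lemma \ref{lem:renewal}. This yields
\[
\E\big[(\vE e^{u_jN_j})^{1/u_j}\big]\le1+Cnd\rho_j\exp\big(C(u_j\rho_j^2)^{1/3}d\big).
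\]
Hence, by \eqref{scales},
\[
\E\big[p_j\log\vE e^{u_jN_j}\big]\le j\log\big(1+C(d/h)(K/j)^a\big)+C\tau^{-1}j^{(2-a)/3}d .
\]
The sum over levels is at most $CK(1+d/h)+C\tau^{-1}d$. Now use \eqref{adm}.
\end{proof}

\begin{lem}\label{lem:shear}
For every level $k$ and every $v$, we have $|\E T_k(v)-m_k|\le C(K+\theta\nv)$.
\end{lem}

\begin{proof}
Write $f(t)=f_k(t,\nu)$. Apply Lemma \ref{lem:crude} to the endpoint law of the polymer of length $t$, which is independent of the later weights. This gives
\begin{equation}\label{incr}
0\le f(t+d)-f(t)\le C(K+\theta d),\qquad 0\le t\le n,\quad 0\le d\le3n .
\end{equation}
A step with mean $v_i$ can be sampled as follows: it is forced to equal $\sgn v_i$ with probability $|v_i|$, and it is fair otherwise. If $\sigma$ is the number of forced steps, (J1) and (J2) show that $\E T_k(v)$ is at least the mean of $f(n-\sigma)$. As $\sigma$ has mean $\nv$, \eqref{incr} gives the lower bound.

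Conversely, a fair step can be sampled by forcing it to equal $-\sgn v_i$ with probability $|v_i|/(1+|v_i|)$, and giving it mean $v_i$ otherwise. So the fair walk can be built as follows. For $i=1,\dots,n$, make $\sigma_i$ forced steps and then one step of mean $v_i$, where the $\sigma_i$ are independent geometric variables with means $|v_i|$. After that, make fair steps. The sum $\sigma=\sum\sigma_i$ has mean $\nv$ and variance at most $2\nv$. With $d=\lceil2\nv+h\rceil$, Chebyshev's inequality shows that $\sigma>d$ has probability at most $1/h$.

Condition on $(\sigma_i)$. By (J2), the expected log-partition function of length $n+d$ is nonnegative, and it is at least $\E T_k(v)$ when $\sigma\le d$. Therefore $(1-1/h)\E T_k(v)\le f(n+d)$ by (J1). From \eqref{incr} we have $f(n+d)\le Ch$. So $\E T_k(v)\le f(n+d)+C\le m_k+C(K+\theta\nv)$.
\end{proof}

\section{Fluctuations of the truncated partition functions}\label{sec:conc}

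For constants $\delta\in(0,1)$ and $A,B\ge1$, put $\lambda_k=\delta/k$ and consider the property
\begin{equation}\tag{$P_k$}
\log\E e^{\lambda_k(T_k(v)-m_k)}\le\lambda_k\big(AD_k+B\theta\nv\big)\qquad\text{for all }v\in(-1,1)^n .
\end{equation}

\begin{prop}\label{prop:conc}
There are $\delta,A,B$, depending only on $a$ and $C_0$, such that $(P_k)$ holds for every level $k$.
\end{prop}

Until this is proved, the constants $C$ do not depend on $\delta,A,B$. We first show that $(P_k)$ controls the gain from the next scale. Let $Z_k(v;\bz)$ be the part of $Z_k(v)$ carried by the paths that visit $\bz$, and let
\[
T_k^+(v)=\log\vE^{\nu,v}\big[e^{H_k+3kN_k}\big].
\]
Given a chain, put $y_i=x_i-x_{i-1}-\sum_{t_{i-1}<t\le t_i}v_t$ for $i\ge2$. Let $y_1$ be the signed distance from $[-8h,8h]$ to the point $x_1-\sum_{t\le t_1}v_t$.

\begin{lem}\label{lem:chain}
Assume $(P_k)$ and write $\lambda=\lambda_k$. For every chain,
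\begin{equation}\label{chain}
\E\big[Z_k(v;\bz)^\lambda;\ \bz\text{ is $k$-heavy}\big]\le(C\rho_k)^m\exp\Big\{\lambda\Big(m_k+AD_k+B\theta\nv+B^2K-\sum_i\frac{y_i^2}{4\Delta_i}\Big)\Big\}.
\end{equation}
Moreover there is $A_*>0$, depending on $a,C_0,\delta,B$ but not on $A$, such that
\begin{equation}\label{plus}
\log\E e^{\lambda(T_k^+(v)-m_k)}\le\lambda\big((A+A_*)D_k+B\theta\nv\big).
\end{equation}
\end{lem}

\begin{proof}
The variable $Z_k(v;\bz)$ is the product of $\prod_ie^{X^k_{z_i}}$ and a factor independent of the weights on $\bz$. Also $\E[e^{\lambda X^k};\eta>k]\le e^2\rho_k\le e^2\rho_k\E e^{\lambda X^k}$. So the left side of \eqref{chain} is at most $(e^2\rho_k)^m\E Z_k(v;\bz)^\lambda$.

Put $\phi_t=y_i/\Delta_i$ for $t_{i-1}<t\le t_i$, and $\phi_t=0$ for $t>t_m$. If $S$ visits $\bz$, then
\[
\sum_t\phi_t(S_t-S_{t-1}-v_t)\ge\sum_iy_i^2/\Delta_i .
\]
Tilting step $t$ by $\phi_t$ changes its mean to $v_t'=\tanh(\operatorname{artanh}v_t+\phi_t)$, and $|v'_t-v_t|\le|\phi_t|$. By Hoeffding's lemma, the moment generating function of the centered step at $\phi_t$ is at most $e^{\phi_t^2/2}$. Thus
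\[
Z_k(v;\bz)\le e^{-\sum_iy_i^2/2\Delta_i}Z_k(v'),\qquad\|v'\|_1\le\nv+\sum_i|y_i| .
\]
Apply $(P_k)$ to $v'$. Since $B\theta|y_i|\le y_i^2/(4\Delta_i)+B^2\theta^2\Delta_i$ and $\theta^2n=K$, we obtain \eqref{chain}.

For \eqref{plus}, use \eqref{expand} with $u=3k$, the subadditivity of $x\mapsto x^\lambda$, and \eqref{chain}. The sum of $e^{-\lambda y_i^2/4\Delta_i}$ over $x_i$ is at most $C\sqrt{\Delta_i/\lambda}$ for $i\ge2$. For $i=1$ it is at most $C(h+\sqrt{n/\lambda})\le Ch/\sqrt\delta$. By Lemma \ref{lem:renewal} and \eqref{scales},
\[
\sum_{\bz}(Ce^{3}\rho_k)^me^{-\lambda\sum_i y_i^2/4\Delta_i}
\le1+\frac{Cnh\rho_k}{\sqrt\delta}\exp\big(Cn(\rho_k^2/\lambda)^{1/3}\big)\le\exp(C_\delta D_k/k).
\]
In the last step we used $D_k/k=(K/k)^{1/\kappa}\ge1$. Take $A_*=B^2+C_\delta/\delta$.
\end{proof}

Next we bound the Efron--Stein sum by the gains at the lower levels. Fix $v$. For two paths let
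\[
G(S,S')=\sum_{1\le t\le n:\ S_t=S'_t}\big((Y_{t,S_t})_+^2+\beta^2\big).
\]
For a level $k$, define
\[
G_0=\log\mu_1^{\otimes2}(e^G),\qquad G_j=T_j^+(v)-T_j(v)=\log\mu_j(e^{3jN_j}),\qquad\cG_k=G_0+\sum_{j<k}jG_j .
\]
Let $\cA$ be a deterministic set of paths with positive probability. Put $T^\cA=\log\vE^{\nu,v}[e^{H_k};\cA]$ and $g=T_k(v)-T^\cA\ge0$. Let $T^{\cA,z}$ be obtained by resampling $\eta_z$, and let $V^\cA=\sum_z\E'(T^\cA-T^{\cA,z})_+^2$, where $\E'$ averages over the new weight.

\begin{lem}\label{lem:V}
We have $V^\cA\le C(\cG_k+kg)$.
\end{lem}

\begin{proof}
Let $\pi=\mu_k(\,\cdot\,|\cA)$, let $\pi(z)$ be the probability that it visits $z$, and put $e_j=j\pi(N_j)$. Primes denote resampled weights. By convexity,
\[
(T^\cA-T^{\cA,z})_+\le\pi(z)\big(X_z^k-X_z^{k\prime}\big)_+\le\pi(z)\big(X^k_z-Y_z+(Y_z)_++(Y_z')_-\big).
\]
Also $(X^k-Y)^2\le3\sum_{j<k}j^2\ind\{\eta>j\}$. Therefore
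\begin{equation}\label{V1}
V^\cA\le C\sum_{j<k}je_j+C\pi^{\otimes2}(G).
\end{equation}
Write $\Ent$ for relative entropy. For $j\le k$ we have $T_j(v)\le T_k(v)$, and so
\[
\Ent(\pi|\mu_j)=\pi(H_k-H_j)+T_j(v)-T^\cA\le\sum_{j\le i<k}e_i+g .
\]
The entropy inequality $\pi(\varphi)\le\Ent(\pi|\mu)+\log\mu(e^\varphi)$ now gives $3e_j\le\sum_{j\le i<k}e_i+g+G_j$ for $j<k$. Multiply by $j$ and sum. Since the levels $j\le i$ add up to less than $2i$, we get
\[
\sum_{j<k}je_j\le kg+\sum_{j<k}jG_j .
\]
In the same way, $\pi^{\otimes2}(G)\le2\Ent(\pi|\mu_1)+G_0\le2\sum_{j<k}e_j+2g+G_0$. Insert these two bounds in \eqref{V1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
Let $k$ be a level and assume $(P_j)$ for all levels $j<k$. For $k=1$ nothing is assumed. Fix $v$, and write $T=T_k(v)$. This variable is integrable and bounded above. For $0\le s\le\lambda_k$, let $Q_s$ be the law of the environment with density $e^{sT}/\E e^{sT}$, and let $\cE(s)=\Ent(Q_s|\pr)$. Let $V$ be $V^\cA$ for the set of all paths. The symmetrized modified logarithmic Sobolev inequality \cite[Theorem 6.15]{BLM13} states that
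\begin{equation}\label{lsi}
\cE(s)\le s^2Q_s(V).
\end{equation}

We bound $Q_s(\cG_k)$. Both $T_j(v)$ and $e^{sT}$ increase with the weights. By Harris' inequality and Lemma \ref{lem:shear},
\begin{equation}\label{harris}
Q_s(T_j(v))\ge\E T_j(v)\ge m_j-C(K+\theta\nv),\qquad j\le k .
\end{equation}
For $j<k$, the entropy inequality and \eqref{plus} bound $Q_s(T_j^+(v)-m_j)$. With \eqref{harris} this gives
\[
Q_s(G_j)\le\cE(s)/\lambda_j+C\big((A+A_*)D_j+B\theta\nv\big).
\]

For $G_0$, write $G_0=\log Z^{(2)}-2T_1(v)$ with $Z^{(2)}=(\vE^{\nu,v})^{\otimes2}[e^{H_1(S)+H_1(S')+G}]$. Let $I_n$ be the number of meetings of $S$ and $S'$. Then $\E Z^{(2)}=e^{2n\Lambda}(\vE^{\nu,v})^{\otimes2}[e^{uI_n}]$, where
\[
u=\log\E e^{2Y+Y_+^2+\beta^2}-2\Lambda\in[0,C\beta^2].
\]
By Lemma \ref{lem:meet}(a), \eqref{adm} and $\beta^4n\le D_1$, we have $\log\E Z^{(2)}\le2n\Lambda+C(D_1+\theta\nv)$. Next, cut time into blocks of length at most $\tau$. Then (J1) and Lemma \ref{lem:bulk} give $m_1\ge n\Lambda-CD_1$. So the entropy inequality and \eqref{harris} yield
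\[
Q_s(G_0)\le\cE(s)+C(D_1+\theta\nv).
\]

Summing with \eqref{geom} and using Lemma \ref{lem:V}, we find $C_1\ge1$ such that
\begin{equation}\label{QV}
\max\{Q_s(\cG_k),Q_s(V)\}\le C_1\Big(\frac{k^2}\delta\cE(s)+(A+A_*)kD_k+Bk\theta\nv\Big).
\end{equation}
Choose $\delta=1/(4C_1)$. Then $s^2C_1k^2/\delta\le1/4$, and \eqref{lsi} implies
\[
\cE(s)\le2C_1s^2k\big((A+A_*)D_k+B\theta\nv\big).
\]
The function $s^{-1}\log\E e^{s(T-\E T)}$ tends to $0$ as $s\downarrow0$, and its derivative is $\cE(s)/s^2$. Integrating up to $\lambda_k$ gives
\[
\lambda_k^{-1}\log\E e^{\lambda_k(T-\E T)}\le\tfrac12\big((A+A_*)D_k+B\theta\nv\big).
\]
By Lemma \ref{lem:shear}, $\E T-m_k\le C_2(D_k+\theta\nv)$ for some $C_2\ge1$. So $(P_k)$ holds if we take first $B=2C_2$ and then $A=A_*+2C_2$. These choices do not depend on $k$.
\end{proof}

From now on $\delta,A,B$ are absorbed in the constants. Take $s=0$, $v=0$ and $k=k_*$ in \eqref{QV}. The Efron--Stein inequality $\Var T^\cA\le\E V^\cA$ and Lemma \ref{lem:V} then give, for every $\cA$,
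\begin{equation}\label{var}
\Var T^\cA\le CK(K+\E g)\qquad(k=k_*,\ v=0).
\end{equation}
It remains to remove the truncation.

\begin{prop}\label{prop:upper}
The following bounds hold, where $\mu_k$ has no drift.
\begin{enumerate}[\upshape(a)]
\item $0\le m_\infty-m_k\le CD_k$ for every level $k$.
\item $\E|T_\infty(0)-m_\infty|\le CK$.
\item $\E\log\mu_k(e^{\theta|S_n|})\le CK$ for $k=\infty$ and for every level $k\ge K/16$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{top}
\E(T_\infty(v)-m_{k_*})_+\le CK\qquad\text{whenever }\nv\le h .
\end{equation}
Let $k=k_*$ and put
\[
M(r)=\sum_{1\le t\le n,\ |x|\le r}(\eta_{t,x}-k)_+,\qquad\Xi=\sup_{r\ge0}\Big(M(r)-\frac{r^2}{32n}\Big).
\]
If a path visits a site with $\eta>k$, select such a site $z=(t,x)$ with $|x|$ maximal. Then $H_\infty\le H_k+M(|x|)$. Hence $Z_\infty(v)\le e^\Xi U$, where
\[
U=Z_k(v)+\sum_{z=(t,x)}\ind\{\eta_z>k\}\,e^{x^2/32n}Z_k(v;z).
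\]
For the chain consisting of $z$ we have $|x|\le|y_1|+9h$, so $x^2/32n\le y_1^2/16n+6K$. By $(P_k)$ and \eqref{chain},
\[
\E U^{\lambda_k}\le Ce^{\lambda_km_k}(1+nh\rho_k)\le Ce^{\lambda_km_k}.
\]
This gives $\E(\log U-m_k)_+\le CK$.

Since $a>2$, \eqref{hyp} and \eqref{scales} give $\E M(2^ih)\le C2^iK$ and $\Var M(2^ih)\le C2^iK^2$ for $i\ge0$. Moreover
\[
\Xi\le M(h)+\sum_{i\ge0}\big(M(2^{i+1}h)-4^iK/32\big)_+ .
\]
For $i$ larger than a constant, $\E M(2^{i+1}h)\le4^iK/64$. The inequality $(x-y)_+\le x^2/y$, valid for $y>0$, then bounds the mean of the $i$th term by $C2^{-i}K$. Thus $\E\Xi\le CK$, which proves \eqref{top}.

For $k<k_*$ we have $T_{2k}\le T_k^+$, so \eqref{plus} gives $m_{2k}-m_k\le CD_k$. Together with \eqref{geom} and \eqref{top}, this proves (a). Part (b) follows from $\E|T_\infty(0)-m_\infty|=2\E(T_\infty(0)-m_\infty)_+$ and \eqref{top}. For (c), let $v_t=\tanh\theta$ for all $t$, so that $\nv\le h$. Then
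\[
\log\mu_k(e^{\theta|S_n|})\le\log2+8\theta h+n\log\cosh\theta+\max_\pm T_\infty(\pm v)-T_k(0).
\]
By \eqref{top} and (a), the right side has mean at most $CK$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For the lower bounds we must estimate the cost of pinning the polymer. We keep an admissible $n$ and apply the previous sections at various lengths $t\in[\tau,n]$. Define
\[
b(t)=\sup\big\{f_\infty(t,\nu):\ \nu\text{ a law on }2\Z\cap[-h_t,h_t]\big\},\qquad
q(t,x)=\E\log\vE\big[e^{\sum_{i\le t}X^\infty_{i,S_i}};S_t=x\big].
\]
For even $t$, let $w(t)=q(t,0)-\log\vP(S_t=0)$. We will show that $b$ is almost subadditive, and that $w$ is close to $b$.

\begin{lem}\label{lem:bridge}
The function $w$ is non-decreasing. If $|x|\le t$ and $t-x$ is even, then
\[
q(t,x)\ge w(t-|x|)-x^2/t-\log(t+1).
\]
\end{lem}

\begin{proof}
Take a uniform arrangement of given numbers of up and down steps, and insert one more up step at a uniform position. The result is again a uniform arrangement. By (J1) and (J2), the quantity $q(t,x)-\log\vP(S_t=x)$ therefore cannot decrease when $(t,x)$ is replaced by $(t+1,x+1)$. The same holds for $(t+1,x-1)$. Finally, $\vP(S_t=x)\ge(t+1)^{-1}e^{-x^2/t}$.
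\end{proof}

\begin{lem}\label{lem:sub}
Let $8\tau\le t\le n$ and $t=\ell_1+\dots+\ell_p+d$, where $p\le3$, $\ell_i\ge t/8$ and $d\ge0$. Then
\[
b(t)\le\sum_ib(\ell_i)+C(K_t+\theta_td+\log t).
\]
\end{lem}

\begin{proof}
Let $k$ be the largest power of two with $k\le K_{t/8}$. For $\ell\in[t/8,t]$ we have $K_\ell/16\le k\le K_\ell$, $h_t\le8h_\ell$ and $\theta_t\le\theta_\ell$. We claim that every finitely supported law $\mu$ on one parity class satisfies
\begin{equation}\label{spread}
f_k(\ell,\mu)\le b(\ell)+\log\mu(e^{\theta_t|x|})+C(K_t+\log t).
\end{equation}
To see this, tile the parity class by translates $J_i$, $i\in\Z$, of $2\Z\cap[-h_\ell,h_\ell]$, with $J_i$ at distance at least $(|i|-1)h_\ell$ from $0$. Let $Z^{(i)}$ be the partition function at level $k$ and length $\ell$, started from the uniform law on $J_i$. The one started from $\mu$ is at most
\[
\mu(e^{\theta_t|x|})\,|J_0|\,\max_ie^{-\theta_th_\ell(|i|-1)}Z^{(i)}.
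\]
Property $(P_k)$ at length $\ell$ gives $\E(Z^{(i)})^{\lambda_k}\le Ce^{\lambda_kb(\ell)}$, and we have $\lambda_k\theta_th_\ell\ge c$. So the maximum has $\lambda_k$th moment at most $Ce^{\lambda_kb(\ell)}$. This proves \eqref{spread}.

Now take $\nu$ as in the definition of $b(t)$. By Proposition \ref{prop:upper}(a), $f_\infty(t,\nu)\le f_k(t,\nu)+CK_t$. Let $\nu_0=\nu$, and let $\nu_i$ be the endpoint law of the level $k$ polymer of length $\ell_1+\dots+\ell_i$. By independence,
\[
f_k(t,\nu)=\sum_{i=1}^p\E f_k(\ell_i,\nu_{i-1})+\E f_k(d,\nu_p).
\]
Proposition \ref{prop:upper}(c) gives $\E\log\nu_i(e^{\theta_t|x|})\le CK_t$ for $i\ge1$, and this is clear for $i=0$. Apply \eqref{spread} to the terms of the sum and Lemma \ref{lem:crude} to the last term.
\end{proof}

\begin{lem}\label{lem:gap}
For even $t\in[\tau,n]$, we have $b(t)-w(t)\le C\big(K_t+\sqrt{t/\tau}\,\log n\big)$.
\end{lem}

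\begin{proof}
Write $\Gamma=b-w$. If $t\le8\tau$, Proposition \ref{prop:upper}(a) with $k=1$ gives $b(t)\le t\Lambda+C$. Lemma \ref{lem:bulk} gives $w(t)\ge t\Lambda-C$. So $\Gamma(t)\le C$ in this range.

Let $t>8\tau$, $s=2\lfloor t/8\rfloor$ and $\ell=t-2s$. Consider the system of length $\ell$ without drift, at its top level $k_*$. Start it from a law $\nu$ that attains $b(\ell)$ up to an error of $1$. Let $\cA=\{|S_\ell|\le Rh_\ell\}$, with $R\ge1$ a large constant. By Proposition \ref{prop:upper}(c) and Markov's inequality, $\mu_{k_*}(\cA)\ge1/2$ with probability at least $1/2$. So $g=-\log\mu_{k_*}(\cA)$ has a median in $[0,\log2]$. By \eqref{var}, applied to $\cA$ and to the set of all paths, $\Var g\le CK_t(K_t+\E g)$. Mean and median differ by at most one standard deviation, so $\E g\le CK_t$. With Proposition \ref{prop:upper}(a) we obtain
\[
\E T^\cA\ge b(\ell)-CK_t .
\]

Place this system in the time interval $(s,s+\ell]$. Choose even $y,y'\in[-Rh_t,Rh_t]$ that maximize its untruncated partition function from $y$ to $y'$. The logarithm of the maximum is at least $T^\cA-C\log t$. The pair $(y,y')$ is independent of the weights at other times. Joining $(0,0)$ to $(s,y)$ and $(s+\ell,y')$ to $(t,0)$, we get
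\[
w(t)\ge q(t,0)\ge b(\ell)+2\min_{y\in2\Z,\ |y|\le Rh_t}q(s,y)-C(K_t+\log t).
\]
Put $s'=s-2\lceil Rh_t/2\rceil$. Since $h_t\le\tau^{-1/2}t$ and $\beta$ is small, $s'\in[t/8,t/4]$. By Lemma \ref{lem:bridge},
\[
w(t)\ge b(\ell)+2w(s')-C(K_t+\log t).
\]
Lemma \ref{lem:sub}, with lengths $s',\ell,s'$ and $d=2(s-s')\le Ch_t$, gives
\[
b(t)\le b(\ell)+2b(s')+C(K_t+\log t).
\]
Hence $\Gamma(t)\le2\Gamma(s')+C(K_t+\log t)$. Iterate until the length lies in $[\tau,8\tau]$. The number $I$ of steps satisfies $2^I\le\sqrt{t/\tau}$, and
\[
\Gamma(t)\le C\sum_{i=0}^I2^i\big(4^{-i\kappa}K_t+\log n\big).
\]
The lemma follows because $\kappa>1/2$.
\end{proof}

\begin{prop}\label{prop:lower}
Let $n\ge8\tau$ be admissible, with $\sqrt{n/\tau}\,\log n\le K$. Start the walk at $0$ without drift, and write $T=T_\infty(0)$. There is a constant $C_3$ such that, for all $u\ge1$,
\[
\pr\big(T\ge\E T+uK\text{ and }\mu_\infty(S_n\ge h)\ge\tfrac14\big)\ge c\min\big\{1,\ nh\,\pr(\eta>(u+C_3)K)\big\}.
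\]
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of $z=(t,x)$ with $n/3\le t\le n/2$, $h\le x\le2h$ and $t-x$ even. Then $|\mathcal B|\ge cnh$. For $z\in\mathcal B$ define
\[
T^z=\log\vE\big[e^{H_\infty-X^\infty_z};S_t=x\big],\qquad\bar T^z=\log\vE\big[e^{H_\infty};S_t\ne x\big].
\]
Let $\mu^z$ be the polymer measure from $z$ to time $n$. These three objects are independent of $\eta_z$.

Let $t'$ be the even number among $n-t$ and $n-t-1$. By (J2) and Lemmas \ref{lem:bridge}, \ref{lem:gap} and \ref{lem:sub}, in this order,
\[
\E T^z\ge q(t,x)+q(t',0)-1\ge b(t-x)+b(t')-CK\ge b(n)-CK\ge\E T-CK .
\]
We also have $T^z\le T+|X_z^\infty|$ and $\bar T^z\le T$. So Proposition \ref{prop:upper}(b) gives $\E|T^z-\E T|\le CK$ and $\E(\bar T^z-\E T)_+\le CK$. By reflection symmetry, $\mu^z(S_n\ge x)\ge1/2$ with probability at least $1/2$. For a large constant $C_4$, the event
\[
E_z=\big\{T^z\ge\E T-C_4K,\quad\bar T^z\le\E T+C_4K,\quad\mu^z(S_n\ge x)\ge\tfrac12\big\}
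\]
therefore has probability at least $1/4$.

Put $C_3=2C_4+1$. If $E_z$ holds and $\eta_z>(u+C_3)K$, then $T^z+X^\infty_z\ge\E T+(u+C_4)K\ge\bar T^z$. So the polymer visits $z$ with probability at least $1/2$, and the event in the statement occurs. Let $N$ count the $z\in\mathcal B$ with these two properties, and let $p=|\mathcal B|\,\pr(\eta>(u+C_3)K)$. Then $\E N\ge p/4$ and $\E N^2\le p+p^2$. Hence $\pr(N>0)\ge p/(16(1+p))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\beta=\beta_n$, $\eta=\beta_n\omega$ and $\nu=\delta_0$. Then $\log Z_{n,\beta_n}-T_\infty(0)$ is deterministic, and $\mu_\infty=\vP_{n,\beta_n}$.

In case (i), take $a=\alpha$. Then $K$ and $h$ are constant multiples of $n^\chi$ and $n^\xi$, with $\chi>0$. For $C_0$ large, \eqref{hyp} holds. The second condition in \eqref{adm} holds if
\[
\gamma\min\{2\alpha/3,\,2\}\ge1-\xi=\frac{\alpha-2+\alpha\gamma}{2\alpha-1},
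\]
and this is equivalent to $\gamma\ge\gamma_0(\alpha)$. Since $\sqrt{n/\tau}=K^{1/2\kappa}$ and $2\kappa>1$, the remaining hypotheses of Proposition \ref{prop:lower} hold for large $n$.

The upper bounds follow from Proposition \ref{prop:upper}(b),(c) and Jensen's inequality, as $K/\theta=h$. We have $nh=(K/\beta)^a$, so {\bf(C)} gives $nh\,\pr(\eta>(u+C_3)K)\ge c(u+C_3)^{-\alpha}$. Proposition \ref{prop:lower} now gives the lower bounds. As $u$ is arbitrary, it also shows that every limit law has unbounded support.

In case (ii), take $a<\alpha$ close to $\alpha$. Then $a\in(2,7/2)$, \eqref{hyp} holds, and $\gamma_0(a)<\gamma<3/(2a)$. The same propositions bound the two expectations from above by $CK$ and $Ch$. The lower bounds are smaller by a factor of order at least
\[
\min\{1,nh\,\pr(\eta>CK)\}=(K/\beta)^{a-\alpha}n^{o(1)}.
\]
The exponents of $K$ and $h$ are continuous in $a$. Let $a\uparrow\alpha$.
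\end{proof}

\section{Proof of Theorem \ref{thm:poisson}}\label{sec:poisson}

We use the fact that the constants above are uniform over the laws satisfying \eqref{hyp}. Fix $\eps\in(0,1]$, and take $a=\alpha$ and $\beta=n^{-1/4}$. Let $\pr(\omega>x)=x^{-\alpha}$ for $x\ge1$, and put $\eta=\beta\omega\ind\{\beta\omega>\eps K\}$. Then \eqref{hyp} and \eqref{adm} hold for large $n$, with $C_0$ independent of $\eps$. Also $nh\,\pr(\eta>uK)=u^{-\alpha}$ for $u\ge\eps$. Let $Z=\vE\exp(\sum_{t\le n}\eta_{t,S_t})$. We first show that
\begin{equation}\label{conv}
K^{-1}\log Z\ \xrightarrow[n\to\infty]{(d)}\ \mathcal L_1^\eps .
\end{equation}
This is an easy case of the argument in \cite{BT19a}.

Let $Z^R\ge1$ be the partition function in which the weights with $|x|>Rh$ are removed. Consider the points $(t/n,x/h,\eta_{t,x}/K)$ with $t\le n$, $|x|\le Rh$, $t-x$ even and $\eta_{t,x}>0$. They converge in law to the restriction of the Poisson process to $(0,1]\times[-R,R]\times(\eps,\infty)$, which is finite. Expand
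\[
Z^R=\sum_{\bz}\vP(S\text{ visits }\bz)\prod_i(e^{\eta_{z_i}}-1)
\]
over the chains of these sites. The number of terms is tight. Stirling's formula gives $\log\vP(S_t=x)=-(1+o(1))x^2/2t+O(\log n)$ when $|x|=o(t)$, and we have $K\gg\log n$. So $K^{-1}\log Z^R$ converges in law to the variational problem restricted to $|x|\le R$. That problem increases to $\mathcal L_1^\eps$ as $R\to\infty$.

The total weight $M(r)$ in the strip $|x|\le r$ has mean at most $C_\eps Kr/h$ for $r\ge h$. By Markov's inequality, with probability at least $1-C_\eps/R$ we have $M(2^{i+1}Rh)\le4^iR^2K/4$ for all $i\ge0$. Since $\vP(\max_{t\le n}|S_t|>r)\le2e^{-r^2/2n}$, on this event
\[
0\le Z-Z^R\le2\sum_{i\ge0}e^{-4^iR^2K/4}\longrightarrow0 .
\]
Letting $R\to\infty$ shows that $\mathcal L_1^\eps$ is finite and proves \eqref{conv}.

Let primes denote independent copies. Propositions \ref{prop:upper}(b) and \ref{prop:lower} give
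\[
\E|\log Z-\log Z'|\le CK,\qquad\pr(\log Z-\log Z'\ge K)\ge c,
\]
with constants independent of $\eps$. By \eqref{conv}, Fatou's lemma and the portmanteau theorem,
\[
\E|\mathcal L_1^\eps-\mathcal L_1^{\eps\prime}|\le C,\qquad\pr(\mathcal L_1^\eps-\mathcal L_1^{\eps\prime}\ge1)\ge c .
\]
So $c/2\le\E|\mathcal L_1^\eps-\E\mathcal L_1^\eps|\le C$, and no limit law is degenerate. Finally, the map $(s,x,w)\mapsto(ts,t^{(1+\kappa)/2}x,t^\kappa w)$ preserves the intensity and multiplies the value of every chain by $t^\kappa$. Thus $\mathcal L_t^1$ has the law of $t^\kappa\mathcal L_1^\eps$ with $\eps=t^{-\kappa}$. \qed

\section{Proof of Theorem \ref{thm:iff}}\label{sec:iff}

Put $\eta=\beta_n\omega$, $\eps_n=\beta_nn^{1/4}$, $r=\sqrt{n\log n}$ and $Z=Z_{n,\beta_n}$. Let $Z_{[k]}$ be the partition function with weights $\eta\wedge k$. Under {\bf(A)} we have $|\Lambda_n|\le C\beta_n^2$, and
\[
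W:=e^{-n\Lambda_n}Z_{[1]}=\vE\prod_{t\le n}(1+\beta_n\zeta_{t,S_t}),\qquad\zeta=\beta_n^{-1}\big(e^{\eta\wedge1-\Lambda_n}-1\big).
\]
The variables $\zeta$ are centered, satisfy $|\zeta|\le C(1+|\omega|)$, and converge to $\omega$. So their variance tends to $1$ and their squares are uniformly integrable. For any i.i.d.\ centered arrays with these two properties, the following is known; see \cite{AKQ14,CSZ17} and \cite[Theorem 3.1 and Section 4]{DZ16}.
\begin{itemize}
\item If $\eps_n\to\hat\beta>0$, then $W$ converges in law to $\cZ_{\sqrt2\hat\beta}$, which is a.s.\ positive by \cite{M91}.
\item If $\eps_n\to0$, then $(W-1)/\eps_n$ converges in law to $\mathcal N(0,2\pi^{-1/2})$.
\end{itemize}

\begin{proof}[Proof of sufficiency]
It is enough to show that $e^{-n\Lambda_n}(Z-Z_{[1]})/\eps_n\to0$ in probability. If $\beta_n\le n^{-2}$, a union bound gives $Z=Z_{[1]}$ with probability tending to one. So we may assume $\eps_n\ge n^{-2}$. We claim that, for a small fixed $c>0$ and $k=c\log n$,
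\begin{equation}\label{two}
n^{1+c}\,\pr(\eta>1)=o(\eps_n),\qquad nr\,\E[\eta;\eta>k]=o(\log n).
\end{equation}
In case (i), take $c=1/4$. We have $\pr(\eta>1)\le n^{-3/2+o(1)}$. Integrating \eqref{iff1} beyond $k/\beta_n\asymp n^{1/4}\log n$ gives the second bound. In case (ii), the second bound follows from \eqref{iff2} and Karamata's theorem. Condition \eqref{iff2} also implies $\beta_n\le n^{-3/2\alpha+o(1)}$. Hence
\[
n^{1+c}\,\pr(\eta>1)/\eps_n=n^{3/4+c}\beta_n^{\alpha-1+o(1)}\le n^{c-3/4+3/2\alpha+o(1)},
\]
which tends to zero for small $c$, because $\alpha>2$.

Let $\Lambda_n'=\log\E e^{\eta\wedge k}$. The first bound in \eqref{two} gives $0\le n(\Lambda'_n-\Lambda_n)=o(\eps_n)$. So the nonnegative variable $e^{-n\Lambda_n}(Z_{[k]}-Z_{[1]})$ has mean $o(\eps_n)$.

It remains to treat the weights above $k$. Let $r_i=2^{i+2}r$ and $M(\ell)=2\sum_{t\le n,\,|x|\le\ell}\eta_{t,x}\ind\{\eta_{t,x}>k\}$. By the second bound in \eqref{two} and Markov's inequality, the event
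\[
\mathcal O=\big\{M(r_0)=0\text{ and }M(r_{i+1})\le r_i^2/4n\text{ for all }i\ge0\big\}
\]
has probability tending to one. Condition on the field $\eta\ind\{\eta>k\}$. At a site with $\eta\le k$, the conditional mean of $e^\eta$ is at most $e^{\Lambda_n'}$. At any other site, $e^\eta\le e^{\Lambda'_n+2\eta}$. On $\mathcal O$, only paths that leave $[-r_0,r_0]$ contribute to $Z-Z_{[k]}$. So on $\mathcal O$ the conditional mean of $e^{-n\Lambda'_n}(Z-Z_{[k]})$ is at most
\[
\sum_{i\ge0}\vP\Big(\max_{t\le n}|S_t|>r_i\Big)e^{M(r_{i+1})}\le2\sum_{i\ge0}e^{-r_i^2/4n}\le Cn^{-4}=o(\eps_n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of necessity]
Suppose that the condition fails. Then there is $c>0$ such that, along a subsequence,
\begin{equation}\label{fail}
nr\,\pr(\eta>6\log n)\ge c .
\end{equation}
In case (ii) this follows from regular variation. In case (i), take $x\to\infty$ along a sequence on which $x^6(\log x)^{-11/2}\bar F(x)$ is bounded below. Put $n=\lfloor c'(x/\log x)^4\rfloor$, with $c'$ so small that $6\log n\le\beta_nx$. This gives \eqref{fail}.

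Let $\mathcal B$ be the set of $z=(t,x)$ with $n/2\le t\le n$, $|x|\le r$ and $t-x$ even. For $z\in\mathcal B$ we have $\vP(S_t=x)\ge n^{-4}$. The variable
\[
W_z=\vE\Big[\prod_{i\le n,\ i\ne t}(1+\beta_n\zeta_{i,S_i})\ \Big|\ S_t=x\Big]
\]
has mean one and is independent of $\eta_z$. Apply Lemma \ref{lem:meet}(b) before and after time $t$, with $u\le C\beta_n^2\le Cn^{-1/2}$. This gives $\E W_z^2\le C$, so $\pr(W_z\ge1/2)\ge c$ by the Paley--Zygmund inequality.

Let $N$ count the $z\in\mathcal B$ with $W_z\ge1/2$ and $\eta_z>6\log n$, and let $p=|\mathcal B|\,\pr(\eta>6\log n)$. Then $\E N\ge cp$ and $\E N^2\le p+p^2$. By \eqref{fail}, $\pr(N>0)$ is bounded below along the subsequence. If $z$ is counted by $N$ and $n$ is large, then
\[
Z\ge e^{\eta_z}\,\vP(S_t=x)\,e^{(n-1)\Lambda_n}W_z\ge ne^{n\Lambda_n}.
\]
So $\log Z-n\Lambda_n$ is not tight, and neither limit theorem holds.
\end{proof}

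\appendix
\section{Auxiliary estimates}\label{sec:aux}

\begin{lem}\label{lem:renewal}
For $p=\pm1/2$ and $u>0$,
\[
\sum_{m\ge0}\ \sum_{0=t_0<t_1<\dots<t_m\le n}\ \prod_{i=1}^mu\,(t_i-t_{i-1})^p\le2\exp\big(Cu^{1/(1+p)}n\big).
\]
\end{lem}

\begin{proof}
Multiply each term by $e^{s(n-t_m)}\ge1$, and use $\sum_{t\ge1}t^pe^{-st}\le Cs^{-1-p}$. The sum is then at most $e^{sn}\sum_m(Cus^{-1-p})^m$. Choose $s$ so that the ratio equals $1/2$.
\end{proof}

\begin{lem}\label{lem:meet}
Let $S,S'$ be independent, $I_t=\#\{1\le i\le t:S_i=S_i'\}$, and $0\le u\le1$.
\begin{enumerate}[\upshape(a)]
\item If both walks have law $\vP^{\nu,v}$, the mean of $e^{uI_n}$ is at most $2\exp(Cu^2n+2u\nv)$.
\item If both are simple random walks from $0$, or both are bridges from $(0,0)$ to $(t,x)$ with $|x|\le t/2$, the mean of $e^{uI_t}$ is at most $1+Cu\sqrt t\,e^{Cu^2t}$. In particular, $I_t$ has mean at most $C\sqrt t$.
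\end{enumerate}
\end{lem}

\begin{proof}
Call a time $i$ good if $|v_i|\le1/2$. There are at most $2\nv$ other times, and they contribute a factor at most $e^{2u\nv}$. A sum of independent steps that includes $j$ good ones takes any given value with probability at most $Cj^{-1/2}$. Expand $\prod_i(1+(e^u-1)\ind\{S_i=S_i'\})$ over the good times, and use the Markov property and Lemma \ref{lem:renewal}. This proves (a). If all times are good, we can separate the first meeting. This gives the bound of (b) for every constant drift in $[-1/2,1/2]$ and all $u\le2$.

For a bridge, the law of the first $\lfloor t/2\rfloor$ steps has a bounded density with respect to the walk with drift $x/t$, by the local limit theorem. The same holds after reversing time. Write $I_t\le1+I'+I''$, where $I'$ and $I''$ count the meetings in the two halves. Then use $e^{u(I'+I'')}-1\le\frac12(e^{2uI'}-1)+\frac12(e^{2uI''}-1)$.
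\end{proof}

\begin{lem}\label{lem:bulk}
Assume \eqref{hyp} and let $t\le8\tau$. Let $\langle\cdot\rangle$ denote expectation for the simple random walk from $0$, or for the bridge from $(0,0)$ to $(t,0)$. Then $\E\log\langle e^{\sum_{i\le t}Y_{i,S_i}}\rangle\ge t\Lambda-C$.
\end{lem}

\begin{proof}
Let $H=\sum_{i\le t}Y_{i,S_i}$ and $W=e^{-t\Lambda}\langle e^H\rangle$, so that $\E W=1$. Apply Lemma \ref{lem:meet}(b) with $u=\log\E e^{2Y}-2\Lambda\le C\beta^2$. Since $\beta^4t\le C$, we get $\Var W\le C\beta^2\sqrt t$. The same lemma gives $\E\langle H\rangle^2\le C\beta^2\sqrt t\le C$. By Jensen's inequality, $-\log W\le t\Lambda-\langle H\rangle$. Therefore
\[
\E[-\log W]\le\log2+t\Lambda\,\pr(W<1/2)+\E|\langle H\rangle|\le C(1+\beta^4t^{3/2})\le C,
\]
because $\beta^4\tau^{3/2}=\beta^{4-a}\le1$.
\end{proof}

\end{document}
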